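# Global regularity for the skew mean curvature flow of surfaces with small total curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth complete noncompact surface in $\mathbb R^4$ with sufficiently small $\int|A|^2$, and with higher derivatives of $A$ in $L^2$, evolves under the skew mean curvature flow for all time. It stays embedded and its curvature tends to zero uniformly. The smallness assumption is scale invariant and involves no gauge.

## 1. Introduction

The skew mean curvature flow moves an oriented $d$-dimensional submanifold of $\mathbb R^{d+2}$ by
$$\partial_tF=JH. \tag{1.1}$$
Here $H$ is the mean curvature vector and $J$ is rotation by $\pi/2$ in the normal plane. For $d\ge2$ this is a quasilinear Schrödinger equation. The scale-critical Sobolev space for the second fundamental form $A$ is $\dot H^{d/2-1}$. For surfaces the critical quantity is therefore $\int|A|^2$, which is not conserved [KY]. Song [S1] raised the problem of global existence at small energy.

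The best previous results are as follows.

* Huang and Tataru [HT] proved local well-posedness for large data with $A\in H^s$, $s>d/2$. This is one derivative above scaling.
* For $d\ge3$, after the subcritical results [L2, HLT], small-data global well-posedness was proved in the critical Besov space $\dot B^{d/2-1}_{2,1}$. This is due to Lai, Shao, Zhang and Zhou [LSZZ] for $d\ge5$, and to Shao, Zhang and Zhou [SZZ] for $d\ge3$.
* For $d=2$, Li [L1] obtained global solutions for graphs that are small in $H^k\cap W^{2,q}$, with $k$ large and $q<2$. Ifrim and Tataru [IT] proved global results for general cubic quasilinear Schrödinger equations. Their threshold corresponds to graphs that are small in $H^{5/2+}$, that is, to $A\in H^{1/2+}$.

To my knowledge, no critical result was known for $d=2$, and no result in the critical Sobolev space was known for any $d\geq2$. We prove global regularity for $d=2$ in the critical Sobolev space. This is the counterpart for (1.1) of the small-energy theorem of Bejenaru, Ionescu, Kenig and Tataru [BIKT] for the semilinear Schrödinger map equation.

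Call an immersion $F_0$ of a connected, oriented, noncompact surface into $\mathbb R^4$ *admissible* if it is smooth and complete and $\nabla^kA\in L^2$ for every $k\ge0$. Call a smooth solution *regular* if each norm $\|\nabla^kA(t)\|_{L^2\cap L^\infty}$ is locally bounded in $t$.

**Theorem 1.** *There are absolute constants $\varepsilon_0,C>0$ with the following property. If $F_0$ is admissible and $\|A(0)\|_{L^2}\le\varepsilon_0$, then (1.1) has a unique regular solution with data $F_0$, defined for all $t\in\mathbb R$. Each $F(t)$ is a proper embedding of the plane, and*
$$\sup_t\|A(t)\|_{L^2}\le C\|A(0)\|_{L^2},\qquad \int_{\mathbb R}\|A(t)\|_{L^\infty}^4dt<\infty,\qquad \lim_{t\to\pm\infty}\|A(t)\|_{L^\infty}=0 .$$
*For each $k\ge1$ there is $\varepsilon_k>0$ such that $\|A(0)\|_{L^2}\le\varepsilon_k$ implies $\sup_t\|\nabla^kA(t)\|_{L^2}<\infty$.*

The initial curvature may be arbitrarily large pointwise, and the surface need not be close to a plane. For example, take $(x,0,0)$ and rotate it in the $(x_1,x_3)$-plane by the angle $\eta\log\log(e+|x|^2)$, with $\eta$ small. The resulting surface satisfies the hypotheses and has no tangent plane at infinity.

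The estimates also give global solutions for data with only the critical regularity.

**Corollary 2.** *Let $F_0:\mathbb R^2\to\mathbb R^4$ be Lipschitz, with $\frac12|\xi|\le|dF_0\,\xi|\le2|\xi|$ a.e. and $\|\nabla^2F_0\|_{L^2}$ sufficiently small. Then there is a continuous $F:\mathbb R\times\mathbb R^2\to\mathbb R^4$ such that:*

* *$F(0)$ is an orientation-preserving bi-Lipschitz reparametrization of $F_0$;*
* *each $F(t)$ is conformal, with $\frac12\le|\partial_1F|^2\le2$;*
* *$\nabla^2F\in L^\infty_tL^2_x$, $\partial_tF\in L^\infty_tL_x^{2,\infty}$, and $(\partial_tF)^\perp=JH$ a.e.*

We do not claim uniqueness of these rough solutions, nor scattering to linear waves.

**Method.** In conformal coordinates the two components of the Gauss map solve Schrödinger map equations for a moving metric (compare [S2]). We use frequency envelopes [T] and bilinear estimates derived from interaction Morawetz identities [PV, CGT]. Such estimates were used for Schrödinger maps in [Sm], for quasilinear equations in [IT], and for (1.1) in [LSZZ, SZZ]. In two dimensions they do not give the $L^4_{t,x}$ Strichartz bound. As in [IT], a cancellation for parallel waves must replace it.

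The main new step is the estimate for the metric in Lemma 6. It rests on an exact quadratic double-divergence identity for the conformal factor. It also uses the relation $m\cdot m=0$ for the complex normal vector $m$, which removes the products that would require $L^4_{t,x}$.

## 2. The equations

### 2.1. Results used

**(F1) Local theory** [HT, Theorems 1.2, 1.3 and Lemma 7.2]. An admissible immersion of $\mathbb R^2$ whose metric is uniformly equivalent to the Euclidean one generates a unique local solution. The lifespan is bounded below in terms of the equivalence constant and $\sum_{k\le7}\|\nabla^kA\|_2$. The intrinsic Sobolev norms satisfy $\frac d{dt}\|A\|_{H^k}^2\le C_k\|A\|_\infty^2\|A\|^2_{H^k}$.

For such metrics, the Kato and Sobolev inequalities bound $\|\nabla^kA\|_\infty$ by $L^2$ norms. The time derivative of the metric is $O(|A|^2)$. Hence the solution is regular, and it continues as long as $\|A\|_\infty$ stays bounded.

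**(F2) Huber, Müller–Šverák** [MS, §4]. A complete connected noncompact oriented immersed surface $\Sigma$ with $\int|A|^2<\infty$ is conformally a compact surface with finitely many punctures. In a conformal coordinate $z\to\infty$ at the $i$-th end, the metric is $e^{2\varphi}|dz|^2$, where $\varphi-(m_i-1)\log|z|$ converges for an integer $m_i\ge1$. The total Gauss curvature is $2\pi(\chi(\Sigma)-\sum m_i)$. If $\int|A|^2<4\pi$, the immersion is a proper embedding.

**(F3) Hélein** [H, Lemma 5.1.4]. A field of oriented 2-planes over a disc with small Dirichlet energy $E$ has an orthonormal frame with Dirichlet energy at most $CE$.

**(F4) Wente** [W; H, Chapter 3]. If $\Delta\varphi=\partial_2u\cdot\partial_1v-\partial_1u\cdot\partial_2v$ on $\mathbb R^2$ and $\varphi\to0$ at infinity, then $\|\varphi\|_\infty\le C\|\nabla u\|_2\|\nabla v\|_2$.

### 2.2. Conformal coordinates

For small $\varepsilon_0$, (F2) forces $\chi(\Sigma)=\sum m_i$. So $\Sigma$ is a plane with $m_1=1$. We may take $F_0$ conformal on $\mathbb R^2$, with $\varphi\to0$ at infinity. The Gauss equation and elliptic regularity bound all derivatives of $\varphi$.

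Let $\tilde F$ be the solution from (F1) on a compact interval $I=[0,t_0]$. The time derivative of its metric is quadratic in $A$. Therefore the Beltrami coefficient $\beta(t)$ of this metric is smooth in $t$ with values in every $W^{k,p}$, $1\le p\le\infty$, and $\sup|\beta|<1$.

Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms. For $p<2$ close to $2$, the function $(1-\beta\mathcal S)^{-1}\beta$ is smooth in $t$ with values in $W^{k,p}$ for all $k$. By [AB],
$$\Psi=z+\mathcal C(1-\beta\mathcal S)^{-1}\beta$$
is a smooth family of diffeomorphisms giving conformal coordinates. Both $D\Psi-\mathrm{Id}$ and $\partial_t\Psi$ vanish at infinity together with their derivatives. Thus $F=\tilde F\circ\Psi^{-1}$ satisfies
$$\partial_jF\cdot\partial_kF=g\,\delta_{jk},\qquad g=e^{2\varphi},\qquad \partial_tF=JH+V^j\partial_jF,$$
where $\varphi$ and $V$ vanish at infinity together with their derivatives. Put $\gamma=1/g$.

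### 2.3. Frames

Let $e_j=e^{-\varphi}\partial_jF$. Let $\nu_1$, $\nu_2=J\nu_1$ be an orthonormal normal frame, and let $m=\nu_1+i\nu_2$. The dot product is complex bilinear. Greek indices run over $0,1,2$, with $\partial_0=\partial_t$. Define
$$h_{\alpha k}=\partial_\alpha e_k\cdot m,\qquad \omega_\alpha=\partial_\alpha e_1\cdot e_2,\qquad\theta_\alpha=\partial_\alpha\nu_1\cdot\nu_2,\qquad q=h_{11}+h_{22}.$$
Then
$$\partial_\alpha e_1=\omega_\alpha e_2+\operatorname{Re}(h_{\alpha1}\bar m),\quad \partial_\alpha e_2=-\omega_\alpha e_1+\operatorname{Re}(h_{\alpha2}\bar m),\quad \partial_\alpha m=-i\theta_\alpha m-h_{\alpha k}e_k. \tag{2.1}$$
The symmetry of $\nabla^2F$ gives
$$h_{12}=h_{21},\qquad(\omega_1,\omega_2)=(-\partial_2\varphi,\partial_1\varphi),\qquad \Delta F=e^\varphi\operatorname{Re}(q\bar m). \tag{2.2}$$

For each sign put
$$\psi_\alpha^\pm=h_{\alpha1}\pm ih_{\alpha2},\qquad a^\pm_\alpha=\theta_\alpha\pm\omega_\alpha,\qquad D^\pm_\alpha=\partial_\alpha+ia_\alpha^\pm .$$
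We usually omit the sign. The compatibility conditions for (2.1) are
$$D_\alpha\psi_\beta=D_\beta\psi_\alpha,\qquad\partial_\alpha a_\beta-\partial_\beta a_\alpha=\operatorname{Im}(\psi_\alpha\bar\psi_\beta). \tag{2.3}$$

The flow gives $h_{0k}=V^jh_{jk}+ie^{-\varphi}(\partial_k+i\theta_k)(e^{-\varphi}q)$. Since $q=\psi_1\mp i\psi_2$, equations (2.2) and (2.3) yield
$$\psi_0=V^j\psi_j+i\gamma(D_1\pm iD_2)q=V^j\psi_j+i\gamma D_j\psi_j. \tag{2.4}$$

Differentiating the metric in time gives
$$(\partial_tg-V\cdot\nabla g)\delta_{jk}=2\operatorname{Im}(q\bar h_{jk})+g(\partial_jV^k+\partial_kV^j).$$
Divide by $g$, and take the trace and the divergence of the trace-free part. This gives
$$\partial_t\gamma=V\cdot\nabla\gamma-\gamma\operatorname{div}V,\qquad V^k=-2\Delta^{-1}\partial_j\big(\gamma\operatorname{Im}(q\bar h_{jk})\big). \tag{2.5}$$

The normal curvature $\mathcal F_{\alpha\beta}=\partial_\alpha\theta_\beta-\partial_\beta\theta_\alpha$ does not depend on the frame and lies in every $W^{k,1}$. By the Bianchi identity, the one-form $\Delta^{-1}\partial_j\mathcal F_{j\alpha}$ has curvature $\mathcal F$. It therefore differs from $\theta$ by an exact form on $I\times\mathbb R^2$, and we rotate the frame so that the two agree. Since $\omega_\alpha$ also vanishes at infinity,
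$$\partial_ja_j=0,\qquad a_\alpha=\Delta^{-1}\partial_j\operatorname{Im}(\psi_j\bar\psi_\alpha). \tag{2.6}$$

From now on $\psi$, $h$, $a$ denote the collections of spatial components, with both signs. The vectors $\psi$ and $h$ are complex-linear functions of each other, and $\|\psi\|^2_{L^2(dx)}=2\int|A|^2$. Also $\psi\in C^1(I;H^k)$ for all $k$.

### 2.4. Schematic form

We use the following notation.

* $\Gamma$ is any component of $a$, $\gamma a$ or $V$. By (2.2), $\nabla\gamma$ is a linear combination of these.
* $u\star v$ is a constant-coefficient combination of products of components, without complex conjugation.
* $\mathcal R_k$ is a Fourier multiplier that is homogeneous of degree $k$ and smooth away from the origin.

Insert (2.4) into $D_0\psi_k=D_k\psi_0$ and use $D_kD_j\psi_j=D_jD_j\psi_k+i(\partial_ka_j-\partial_ja_k)\psi_j$. With $W=2\gamma a-V$, we obtain
$$\mathcal L\psi:=\Big(\partial_t+W\cdot\nabla+\tfrac12\operatorname{div}W+ia_0-i\partial_j\gamma\partial_j\Big)\psi=\nabla\gamma\star\nabla\psi+U\star\psi. \tag{2.7}$$
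Here $U$ is a linear combination of terms $\nabla\Gamma$ and $\Gamma\Gamma$. The coefficients $W$, $a_0$, $\gamma$ are real.

Next, (2.3) gives $\operatorname{Re}(D_k\psi_k\,\bar\psi_j)=\partial_k[\operatorname{Re}(\psi_k\bar\psi_j)-\frac12\delta_{jk}\psi_l\bar\psi_l]$. So (2.4) and (2.6) give
$$a_0=\sum\mathcal R_0(\gamma T)+\sum\mathcal R_{-1}(\Gamma T), \tag{2.8}$$
where each $T$ is a component of $\psi$ times a component of $\bar\psi$.

Finally, (2.3) gives $\partial_1h_{2k}-\partial_2h_{1k}=a\star h$. Since $h$ is symmetric,
$$h=h^\circ+r,\qquad h^\circ=\nabla^2\Delta^{-1}q,\qquad r=\sum\mathcal R_{-1}(a\star h). \tag{2.9}$$

## 3. The bootstrap

### 3.1. Notation

Space-time norms are over $I\times\mathbb R^2$. We write $L^pL^q=L^p_tL^q_x$ and $L^p=L^pL^p$, while $\|\cdot\|_p$ is a spatial norm. Put $u^z(x)=u(x-z)$.

The letters $K,L,M,N$ denote dyadic numbers. The projection $P_{\le N}$ has a real radial symbol, equal to $1$ for $|\xi|\le N$ and to $0$ for $|\xi|\ge2N$. Write $u_N=P_Nu=(P_{\le N}-P_{\le N/2})u$ and $\tilde u_N=\sum_{N/4\le M\le4N}u_M$. Then
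$$P_M(uv)=P_M(\tilde u_Mv_{\le M/8})+P_M(u_{\le16M}\,v_{M/8<\cdot\le4M})+\sum_{N\ge8M}P_M(\tilde u_Nv_N). \tag{3.1}$$

Let $\Phi_L(x)=L^2\langle Lx\rangle^{-5/2}$. For $L\lesssim N$ we have $\Phi_L*\Phi_N\lesssim\Phi_L$ and $\Phi_L\lesssim(N/L)^{1/2}\Phi_N$. If $u$ has frequency $\lesssim N$, then $|u|^2\lesssim\Phi_N*|u|^2$.

A *$K$-average* of an expression depending on translation parameters $y$ is its integral against a measure $\nu$ with $\int\langle Ky\rangle\,d|\nu|\lesssim1$. For instance, if $u$ has frequency $\lesssim K$, then $K^{-1}\nabla u$ is a $K$-average of $u^y$.

### 3.2. The main proposition

We may assume $\psi(0)\ne0$. Fix $s\ge2$ and $\delta=1/10$, and set
$$c_K=\sum_N\min\{(N/K)^s,(K/N)^\delta\}\|\psi_N(0)\|_2,\qquad \varepsilon=\|c\|_{\ell^2},\qquad b_K=c_K\sum_{N\le K}(N/K)^{1/2}c_N .$$
Then $\varepsilon\approx\|\psi(0)\|_2$. For $N\ge K$,
$$(K/N)^s\le \frac{c_N}{c_K}\le(N/K)^\delta,\qquad (K/N)^{2s}\le \frac{b_N}{b_K}\le(N/K)^{2\delta}.$$
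Also $c_K^2\le b_K\lesssim\varepsilon c_K$ and $\sum b_K\lesssim\varepsilon^2$.

Define
$$\Theta_N(u,v)=\sup_{R\ge1/N,\ z}\ \frac1R\int_I\iint_{|x-y|\le R}|u(t,x)|^2|v^z(t,y)|^2\,dx\,dy\,dt .$$
Its square root is a translation-invariant seminorm in each argument.

Let $C_0\ge16$ be an absolute dyadic constant, to be chosen in §7. Let $\Lambda=\Lambda(t_0)$ be the least constant such that, for all components of $\psi$ and all $z$,
$$\|\psi_K\|_{L^\infty L^2}\le\Lambda c_K, \tag{3.2}$$
$$\Theta_N(\psi_K,\psi_N)\le\Lambda^2K^{-1}c_K^2c_N^2\qquad(K\ge C_0N), \tag{3.3}$$
$$\|\psi_K\overline{\psi^z_N}\|_{L^2\dot H^{1/2}}\le\Lambda K^{1/2}\langle Kz\rangle c_Kc_N\qquad(N\le K<C_0N). \tag{3.4}$$

**Proposition 3.** *There is an absolute constant $C_*\ge2$ such that, if $\varepsilon$ is sufficiently small depending only on $s$, then $\Lambda\le2C_*$ implies $\Lambda\le C_*$.*

We assume $\Lambda\le2C_*$ until the end of §7. Constants in $\lesssim$ may depend on $C_*$, $C_0$ and $s$. Constants written $C$ are absolute and do not depend on these. No constant depends on $I$.

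### 3.3. First consequences

For $K\ge C_0N$ and all $L,z$,
$$\iint(\Phi_L*|\psi_N|^2)|\psi_K^z|^2dx\,dt\lesssim\frac{\min(L,N)}Kc_N^2c_K^2,\qquad\big\||\psi_N||\psi_K^z|\big\|_{L^2}\lesssim\Big(\frac NK\Big)^{1/2}c_Nc_K. \tag{3.5}$$
For $L\le N$, the first bound follows from (3.3) with $R=2^j/L$, $j\geq0$. The case $L=N$ gives the second bound. Averaging the second bound gives the first for $L>N$. Since $\Phi_L$ is even, the convolution may be placed on either factor.

Together with (3.4), this gives for all $N\le K$
$$\|\psi_K\overline{\psi_N^z}\|_{L^2\dot H^{1/2}}\lesssim N^{1/2}\langle Kz\rangle c_Kc_N. \tag{3.6}$$

Apply $\dot H^{1/2}\subset L^4$ to $|\psi_K|^2$. Then interpolate with (3.2) and use Bernstein's inequality. We get
$$\|\psi_K\|_{L^4L^8}\lesssim K^{1/4}c_K,\quad\|\psi_K\|_{L^{10}L^{20/7}}\lesssim K^{1/10}c_K,\quad\|\psi_K\|_{L^p}\lesssim K^{1-4/p}c_K\ \ (5\le p\le\infty). \tag{3.7}$$

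Finally,
$$\|\psi\|_{L^\infty L^2}+\|a\|_{L^\infty L^2}\lesssim\varepsilon,\qquad\|\varphi\|_{L^\infty}\lesssim\varepsilon^2. \tag{3.8}$$
To prove the bound on $a$, apply (F3) to the tangent and normal planes over large discs and take weak limits. This gives one-forms of $L^2$ norm $O(\varepsilon)$ with the same curls as $\omega$ and $\theta$. Their divergence-free parts are $\omega$ and $\theta$, by Liouville's theorem. It follows that $\|\nabla e_j\|_2\lesssim\varepsilon$. Now (F4) applies to $\Delta\varphi=\partial_2e_1\cdot\partial_1e_2-\partial_1e_1\cdot\partial_2e_2$.

## 4. Space-time bounds for the coefficients

Let $Q$ be any of the Hermitian forms given by
$$Q(h,h)=\operatorname{Im}(\psi_1^\pm\overline{\psi_2^\pm})\qquad\text{or}\qquad Q(h,h)=\operatorname{Im}(q\bar h_{jk}).$$
Each vanishes at $h=\xi\otimes\xi$ for $\xi\in\mathbb R^2$. Write $Q=Q(h,h)=\sum_NQ^{(N)}$, where
$$Q^{(N)}=\sum_{\max(N_1,N_2)=N}Q(h_{N_1},h_{N_2}).$$

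**Lemma 4.** *We have*
$$\|Q^{(N)}\|_{L^2\dot H^{-1/2}}\lesssim N^{-1/2}b_N, \tag{4.1}$$
$$M\|\Gamma_M\|_{L^2}+M^2\|\gamma_M\|_{L^2}+M^2\|g_M\|_{L^2}+\|U_M\|_{L^2}\lesssim b_M, \tag{4.2}$$
$$\|\Gamma_M\|_{L^\infty L^2}\lesssim\varepsilon,\qquad\|\Gamma_{\le M}\|_{L^\infty}\lesssim\varepsilon M,\qquad\|\Gamma\|_{L^2L^\infty}\lesssim\varepsilon^2. \tag{4.3}$$

*Proof.* Put
$$\Lambda_1=\sup_M\frac{M\|a_M\|_{L^2}}{b_M},\qquad \Lambda_2=\sup_M\frac{M^2\|\gamma_M\|_{L^2}}{b_M}.$$
Both are finite. Indeed, $a$ and $\nabla\gamma$ are bounded on $I$ in every $H^k$, while $b_M$ is at least a positive multiple of $\min(M^{2\delta},M^{-2s})$.

By (3.1) and Bernstein's inequality,
$$\|P_N(a\star h)\|_{L^2}\lesssim\|\tilde a_N\|_{L^2}\,\varepsilon N+\|a\|_{L^2L^\infty}c_N+\sum_{M\ge8N}N\|\tilde a_M\|_{L^2}c_M\lesssim\Lambda_1\varepsilon^2c_N .$$
Hence $\|r_N\|_{L^2}\lesssim\Lambda_1\varepsilon^2c_N/N$.

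Consider a term of $Q^{(N)}$. If the ratio of its frequencies is at least $C_0$, it has frequency $\sim N$. By (3.5), these terms sum to $O(N^{-1/2}b_N)$ in $L^2\dot H^{-1/2}$.

For the finitely many remaining terms we use (2.9). The symbol of $Q(h^\circ_{N_1},h^\circ_{N_2})$, as a form in $(q_{N_1},q_{N_2})$, is
$$Q\big(\xi\otimes\xi/|\xi|^2,\ \eta\otimes\eta/|\eta|^2\big).$$
It vanishes at $\xi=\eta$. For $|\xi|\sim|\eta|\sim N$ it can therefore be written as $N^{-1}(\xi-\eta)\cdot\sigma(\xi/N,\eta/N)$ with $\sigma\in C_c^\infty$. Thus $Q(h^\circ_{N_1},h^\circ_{N_2})$ is $N^{-1}$ times the divergence of an $N$-average of $q_{N_1}^y\overline{q_{N_2}^z}$. By (3.6), its $L^2\dot H^{-1/2}$ norm is $O(N^{-1/2}c_N^2)$.

The terms containing $r$ are estimated by $L^2\cdot L^\infty L^4\subset L^2L^{4/3}\subset L^2\dot H^{-1/2}$. They contribute $O(\Lambda_1\varepsilon^2N^{-1/2}c_N^2)$.

This proves (4.1) with an extra factor $1+\Lambda_1\varepsilon^2$. Since $Q^{(N)}$ has frequency at most $4N$,
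$$\|P_MQ\|_{L^2}\lesssim(1+\Lambda_1\varepsilon^2)\sum_{N\gtrsim M}(M/N)^{1/2}b_N\lesssim(1+\Lambda_1\varepsilon^2)b_M .$$
By (2.6), $\Lambda_1\lesssim1+\Lambda_1\varepsilon^2$. So $\Lambda_1\lesssim1$, which gives (4.1) and $\|P_MQ\|_{L^2}\lesssim b_M$.

Next, (3.1) gives $M\|P_M(\gamma a)\|_{L^2}\lesssim(1+\varepsilon\Lambda_2)b_M$. Since $\nabla\gamma=-2\gamma\nabla\varphi$, we get $\Lambda_2\lesssim1$. The same argument applies to $g$. Again by (3.1),
$$\|P_M(\gamma Q)\|_{L^2}\lesssim\|\tilde\gamma_M\|_{L^2}M^2\varepsilon^2+b_M+\sum_{N\ge8M}M\|\tilde\gamma_N\|_{L^\infty L^2}b_N\lesssim b_M .$$
By (2.5), this proves (4.2) for $V$.

The first bound in (4.3) follows from (3.8), and for $V$ from $\|\gamma Q\|_{L^\infty L^1}\lesssim\varepsilon^2$. The other two follow by Bernstein's inequality and summation. Finally, (3.1) gives
$$\|P_M(\Gamma\Gamma)\|_{L^2}\lesssim\varepsilon b_M+\sum_{N\ge8M}(M/N)\varepsilon b_N\lesssim\varepsilon b_M .$$
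This proves the bound for $U$. ∎

## 5. The coefficients seen by a wave of frequency $K$

### 5.1. Norms

Let $\mathcal M$ be the translation-invariant algebra with norm
$$\|w\|_{\mathcal M}=\|w\|_{L^\infty}+\sup_y|y|^{-2/3}\|w^y-w\|_{L^\infty L^3}.$$
It contains all bounded $w$ with $\nabla w\in L^\infty L^2$, in particular $g$ and $\gamma$. It also contains $x/\sqrt{R^2+|x|^2}$, with norm bounded uniformly in $R>0$.

Multiplication by $w\in\mathcal M$ is bounded on $L^2\dot H^{\pm1/2}$. Indeed,
$$\|P_N(wv)\|_2\lesssim\|w\|_\infty\|v_{>N/8}\|_2+\|\tilde w_N\|_3\|v_{\le N/8}\|_6,$$
and $\|\tilde w_N\|_3\lesssim N^{-2/3}\|w\|_{\mathcal M}$. Bernstein's inequality and Schur's test give the bound on $\dot H^{1/2}$. Duality gives it on $\dot H^{-1/2}$.

We measure error terms in the translation-invariant seminorm
$$\|E\|_*=\sup_{\|w\|_{\mathcal M}\le1}\Big|\iint wE\,dx\,dt\Big|\le\|E\|_{L^1}.$$

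Now fix $K$ and set
$$\rho=c_K^{-2}\sum_{K/C_0\le N\le C_0K}|\psi_N|^2 .$$
Then $\|\rho\|_{L^\infty L^1}\lesssim1$ and $\|\rho\|_{L^\infty}\lesssim K^2$. Define
$$\|Z\|_X=\sup_z\iint|Z|\rho^z\,dx\,dt,\qquad\|Z\|_{\mathcal P}=\inf_{Z=Z_1+Z_2}\Big(\|Z_1\|_X+K^{1/2}\|Z_2\|_{L^2\dot H^{-1/2}}\Big).$$
Both are translation invariant and stable under multiplication by $\mathcal M$. Also $\|Z\|_X\lesssim\|Z\|_{L^1L^\infty}$. By (3.6),
$$\|Z\psi_N^y\overline{\psi_{N'}^z}\|_*\lesssim\langle K(y-z)\rangle\,c_K^2\,\|Z\|_{\mathcal P}\qquad\text{for }N,N'\in[K/C_0,C_0K]. \tag{5.1}$$

Put $K_\pm=C_0^{\pm2}K$. If $M\le K_-$ or $M>K_+$, then (3.5) gives
$$\|\Phi_L*|\psi_M|^2\|_X\lesssim\frac{\min(L,M)}{\max(M,K)}c_M^2. \tag{5.2}$$
Let $\psi'$ be either $\psi_{\le K_-}$ or $\psi^{\rm far}:=\psi_{\le K_-}+\psi_{>K_+}$. Summing the square roots in (5.2) gives $\|\Phi_L*|\psi'|^2\|_X\lesssim(L/K)^{1/2}\varepsilon^2$ for $L\le K$. Summing in $L$, we obtain
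$$|Z|\lesssim|\psi'|^2\quad\Longrightarrow\quad\|P_{\le K}\mathcal R_0Z\|_X\lesssim\varepsilon^2. \tag{5.3}$$

### 5.2. Lower-order coefficients

**Lemma 5.** $\ \|\nabla\Gamma\|_{\mathcal P}+\|\Gamma\Gamma\|_{\mathcal P}+\|\partial_t\gamma\|_{\mathcal P}+K^{-1}\|\nabla P_{\le K}a_0\|_{\mathcal P}\lesssim\varepsilon^2$.

*Proof.* The product $\Gamma\Gamma$ is $O(\varepsilon^4)$ in $L^1L^\infty$.

Both $\nabla a$ and $\nabla V$ are sums of terms $\mathcal R_0(wQ)$ with $w\in\{1,\gamma\}$. Their parts of frequency greater than $K$ are $O(K^{-1/2}\varepsilon^2)$ in $L^2\dot H^{-1/2}$, by (4.2). For the parts of frequency at most $K$, write
$$Q=Q(h_{\le K_-},h_{\le K_-})+\sum_{N>K_-}Q^{(N)}.$$
Apply (5.3) to the first term and (4.1) to the sum. The bounds for $\nabla(\gamma a)$ and $\partial_t\gamma$ then follow from the product rule and (2.5).

For $a_0$ we use (2.8). Since $\|\Gamma T\|_{L^2L^1}\lesssim\varepsilon^4$,
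$$K^{-1}\|P_{\le K}\mathcal R_0(\Gamma T)\|_{L^2\dot H^{-1/2}}\lesssim K^{-1/2}\varepsilon^4 .$$
It remains to estimate $K^{-1}\nabla P_{\le K}\mathcal R_0(\gamma T)$. The part of $T$ with both factors in $\psi^{\rm far}$ is covered by (5.3). Every other dyadic pair has one frequency in $(K_-,K_+]$. Those with ratio less than $C_0$ sum to $O(K^{1/2}\varepsilon^2)$ in $L^2\dot H^{1/2}$. The rest sum to $O(\varepsilon^2)$ in $L^2$, by (3.5). Both groups contribute $O(K^{-1/2}\varepsilon^2)$ in $L^2\dot H^{-1/2}$. ∎

### 5.3. The metric

**Lemma 6.** *We have $\|\nabla\gamma\|_{\mathcal P}\lesssim\varepsilon^2/K$. Moreover, for all $z,z'$,*
$$\int_I\iint\frac{|\gamma(x)-\gamma(y)|^2}{|x-y|}\rho^z(x)\rho^{z'}(y)\,dx\,dy\,dt\lesssim\frac{\varepsilon^2}K. \tag{5.4}$$

*Proof.* **Step 1: the frame.** Put $\mu=e^\varphi m$ and $f=\Delta F=\operatorname{Re}(q\bar\mu)$. By (2.1), the components of $\nabla\mu$ and $f$ are sums of terms $\Omega w$. Here $\Omega$ is a component of $\psi$, $\bar\psi$ or $a$, and $\|w\|_{L^\infty}+\|\nabla w\|_{L^\infty L^2}\lesssim1$.

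For $p=5,6$ we have $\|\Omega_M\|_{L^p}\lesssim\varepsilon M^{1-4/p}$. For $\psi$ this is (3.7). For $a$ it follows from (4.2) and (4.3), by interpolation and Bernstein's inequality. Thus
$$\|P_N(\Omega w)\|_{L^p}\lesssim\|\Omega_{\le4N}\|_{L^p}+\sum_{M\ge8N}N\|\Omega_M\|_{L^p}\|\tilde w_M\|_{L^\infty L^2}\lesssim\varepsilon N^{1-4/p}.$$
Together with (3.8), this gives for $p=5,6$
$$\|f_N\|_{L^p}+N\|\mu_N\|_{L^p}\lesssim\varepsilon N^{1-4/p},\qquad\|\mu_N\|_{L^\infty L^2}\lesssim\varepsilon/N,\qquad\|\mu^y-\mu\|_{L^6}\lesssim\varepsilon|y|^{2/3}. \tag{5.5}$$

**Step 2: an exact identity.** For $\mathbb R^4$-valued $u,v$ define
$$\begin{aligned}[u,v]&=2\partial_1\partial_2u\cdot\partial_1\partial_2v-\partial_1^2u\cdot\partial_2^2v-\partial_2^2u\cdot\partial_1^2v\\&=\partial_2^2(\partial_1u\cdot\partial_1v)+\partial_1^2(\partial_2u\cdot\partial_2v)-\partial_1\partial_2(\partial_1u\cdot\partial_2v+\partial_2u\cdot\partial_1v).\end{aligned} \tag{5.6}$$
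The two expressions agree, since both have symbol $-(\xi_1\eta_2-\xi_2\eta_1)^2$. Conformality gives $\Delta g=[F,F]$. Since $\nabla^2F(t)\in L^2$, we may expand this in the pieces $F_N=\Delta^{-1}f_N$.

Let $K_0=K_-/8$. Then $g=1+\sum_{L\le K_0/8}g_L^\flat+g^\sharp$, where
$$g^\flat_L=\Delta^{-1}P_L\sum_{N,N'\le K_0}[F_N,F_{N'}],\qquad g^\sharp=P_{>K_0/8}\,g+\sum_{\max(N,N')>K_0}P_{\le K_0/8}\Delta^{-1}[F_N,F_{N'}].$$
Set $G=\sum_{L\le K_0/8}L\,\Phi_L*|g_L^\flat|$. We claim that
$$\|g^\sharp\|_{L^2\dot H^{1/2}}\lesssim K^{-3/2}\varepsilon^2,\qquad\|G\|_X\lesssim K^{-1}\varepsilon^2. \tag{5.7}$$

**Step 3: the bound for $g^\sharp$.** The first term of $g^\sharp$ is covered by (4.2). In the sum, only pairs with $N\sim N'\gtrsim K$ contribute. Let $S_N$ denote either of the real operators $N\partial_j\Delta^{-1}P_N$. By the second line of (5.6), each pair is a sum of terms
$$(NN')^{-1}P_{\le K_0/8}\mathcal R_0(S_Nf\cdot S_{N'}f).$$

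Let $k_N$ be the kernel of $S_N$. Then $S_Nf=\operatorname{Re}(\bar\mu S_Nq)+\operatorname{Re}E_N$, where
$$E_N=\int k_N(y)(\bar\mu^y-\bar\mu)\,q^y_{\le4N}\,dy+\sum_{M\ge8N}S_N\big(q_M\overline{\tilde\mu_M}\big).$$
By (5.5) and (3.7), $\|E_N\|_{L^3}\lesssim\varepsilon^2N^{-1/3}$. Also $S_Nf$ and $S_Nq$ are $O(\varepsilon N^{1/3})$ in $L^6$. Since $\mu\cdot\mu=0$ and $\mu\cdot\bar\mu=2g$,
$$S_Nf\cdot S_{N'}f=g\operatorname{Re}\big(S_Nq\,\overline{S_{N'}q}\big)+O_{L^2}(\varepsilon^3).$$
The first term on the right is $O(N^{1/2}\varepsilon^2)$ in $L^2\dot H^{1/2}$, by (3.6) and $g\in\mathcal M$. So each pair contributes $O(N^{-3/2}\varepsilon^2)$. Summing over $N\gtrsim K$ gives the first bound in (5.7).

**Step 4: the bound for $G$.** Put $s_N=(N^{-1}\Phi_N*|f_N|^2)^{1/2}$. We first bound $G$ pointwise.

If $N/4\le N'\le4N$, use the second line of (5.6). This pair contributes to $G$ at most a constant times
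$$\sum_{L\lesssim N}LN^{-2}\,\Phi_L*(|f_N|^2+|f_{N'}|^2)\lesssim s_N^2+s_{N'}^2 .$$
If $N'\le N/8$, only $L\sim N$ occurs. By the first line of (5.6) and Cauchy–Schwarz, the contribution is at most a constant times
$$N^{-1}\Phi_N*(|\nabla^2F_N||\nabla^2F_{N'}|)\lesssim(N'/N)^{1/2}s_Ns_{N'}.$$
Therefore
$$G\lesssim\sum_{N\le K_0}N^{-1}\Phi_N*|f_N|^2. \tag{5.8}$$

For $N\le K_0$ write
$$f_N=\operatorname{Re}\sum_{M\le K_-}P_N(q_M\bar\mu)+\operatorname{Re}P_N\zeta,\qquad\zeta=\sum_{M>K_-}q_M\overline{\tilde\mu_M}.$$
If $M\le4N$, then $|P_N(q_M\bar\mu)|^2\lesssim\Phi_N*|q_M|^2$. If $M\ge8N$, we may replace $\mu$ by $\tilde\mu_M$. Then Cauchy–Schwarz and (5.5) give $|P_N(q_M\bar\mu)|^2\lesssim(N/M)^2\,\Phi_N*|q_M|^2$. So for $M\le K_-$, (5.2) yields
$$\big\|N^{-1}\Phi_N*|P_N(q_M\bar\mu)|^2\big\|_X^{1/2}\lesssim K^{-1/2}\min\{(M/N)^{1/2},N/M\}\,c_M .$$
Sum in $M$, square, and sum in $N$. These terms contribute $O(\varepsilon^2/K)$ to the $X$ norm of (5.8).

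The contribution of $\zeta$ to (5.8) is $\lesssim|x|^{-1}*|\zeta|^2$, because $\sum_NN^{-1}\Phi_N\lesssim|x|^{-1}$. By (3.7) and (5.5),
$$\|\zeta\|_{L^{5/2}}\lesssim\varepsilon^2\sum_{M>K_-}M^{1/5-4/5}\lesssim\varepsilon^2K^{-3/5}.$$
By the Hardy–Littlewood–Sobolev inequality and (3.7),
$$\||x|^{-1}*\rho\|_{L^5}\lesssim\|\rho\|_{L^5L^{10/7}}\lesssim K^{1/5}.$$
Hence $\||x|^{-1}*|\zeta|^2\|_X\lesssim\varepsilon^4/K$. This proves (5.7).

**Step 5: conclusion.** Let $g^\flat=\sum g_L^\flat$. Then $|\nabla g^\flat|\lesssim G$, so (5.7) gives $\|\nabla g\|_{\mathcal P}\lesssim\varepsilon^2/K$. The same bound holds for $\nabla\gamma=-\gamma^2\nabla g$.

We also have $|g^\flat(x)-g^\flat(y)|\lesssim|x-y|(G(x)+G(y))$. To see this, use the gradient of $g_L^\flat$ when $L|x-y|\le1$, and its values at $x$ and $y$ otherwise. Since $g\approx1$, it follows that
$$|\gamma(x)-\gamma(y)|^2\lesssim|x-y|\big(G(x)+G(y)\big)+|g^\sharp(x)|^2+|g^\sharp(y)|^2 .$$
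The terms with $G$ contribute $O(\varepsilon^2/K)$ to (5.4). For the others, use $\rho\lesssim K^2$ and Hardy's inequality $\int|v(x)|^2|x-y|^{-1}dx\lesssim\|v\|^2_{\dot H^{1/2}}$. They contribute $O(K^2\cdot K^{-3}\varepsilon^4)$. ∎

## 6. The frequency-localized equation

We first treat the high frequencies of $a_0$, which does not have the null structure of $Q$. Put $M'=32C_0M$ and $\Xi_M=(\Phi_M*|\psi_{>M'}|^2)^{1/2}$.

**Lemma 7.** *We can write $P_Ma_0=\alpha_M+\beta_M$, where $\alpha_M$ has frequency $\sim M$ and*
$$\|\alpha_M\|_{L^2}\lesssim\varepsilon c_M,\qquad|\beta_M|\lesssim\Xi_M^2+\varepsilon\|\Gamma(t)\|_\infty\,\Xi_M .$$

*Proof.* By (2.8), $P_Ma_0$ is a sum of terms $P_M(wT)$ with $w=\gamma$ or $w=\Gamma/M$, each convolved with a normalized Schwartz kernel of scale $1/M$. Let $\beta_M$ be the contribution of the part of $T$ with both factors in $\psi_{>M'}$. It satisfies the stated bound, because $\Xi_M\lesssim\varepsilon M$.

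Let $T'$ be the rest of $T$. Then $\|T'_{\le M/8}\|_{L^\infty}\lesssim\varepsilon^2M^2$. For $N\ge M/4$, a dyadic pair contributing to $T'_N$ has larger frequency $\sim N$ and smaller frequency $\lesssim M$. So (3.6) gives
$$\|T'_N\|_{L^2}\lesssim(M/N)^{1/2}\varepsilon c_N .$$
For both choices of $w$ we have
$$\|w_{\le16M}\|_{L^\infty}\lesssim1,\qquad\|\tilde w_M\|_{L^2}\lesssim b_M/M^2,\qquad\|\tilde w_N\|_{L^\infty L^2}\lesssim\varepsilon/M\quad(N\ge M).$$
Now (3.1) gives $\|P_M(wT')\|_{L^2}\lesssim\varepsilon c_M$. ∎

Let $\mathcal L_K$ be the operator $\mathcal L$ with $(\gamma,W,a_0)$ replaced by
$$(\kappa,\mathcal W,B)=P_{\le K/16}(\gamma,W,a_0).$$
By (3.8), $\frac12\le\kappa\le2$. Put $\mathcal N=\mathcal L_K\psi_K$. It has frequency $\lesssim K$.

**Lemma 8.** $\ \|\mathcal N\,\overline{\psi_K^z}\|_*\lesssim\langle Kz\rangle\,\varepsilon^2c_K^2$.

*Proof.* By (2.7),
$$\mathcal N=[\mathcal L_K,P_K]\psi+P_K(\mathcal L_K-\mathcal L)\psi+P_K(\nabla\gamma\star\nabla\psi+U\star\psi).$$

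*Low-frequency coefficients.* Consider the commutator, together with the part of the last term whose coefficients are truncated by $P_{\le K/16}$. In these terms $\psi$ may be replaced by $\tilde\psi_K$. If $k_K$ is the kernel of $P_K$, then
$$[P_K,Z]v=-\int\!\!\int_0^1k_K(y)\,y\cdot(\nabla Z)^{\tau y}\,v^y\,d\tau\,dy .$$
So all these terms are $K$-averages of $Z^{y}\psi_N^{y'}$, with $K/4\le N\le4K$ and
$$Z\in\{K\nabla\kappa,\ \nabla\mathcal W,\ K^{-1}\nabla B,\ U_{\le K/16}\}.$$
By Lemmas 5 and 6, $\|Z\|_{\mathcal P}\lesssim\varepsilon^2$. Now apply (5.1).

*High-frequency coefficients.* In the remaining terms the coefficient has frequency $M\ge K/8$, and $\psi$ may be replaced by $\psi_{\le32M}$. Set aside the terms with $\beta_M$. By (4.2) and Lemma 7, each remaining term is a $K$-average of translates of expressions $Z\cdot v$, where:

* $Z$ has frequency $\sim M$ and $\|Z\|_{L^2}\lesssim\varepsilon c_M$;
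* $v$ is an $N$-average of translates of $\psi_N$, with $N\le32M$.

If $N\in[K/C_0,C_0K]$, the term vanishes unless $M\sim K$. In that case $\|Z\|_{\mathcal P}\lesssim\varepsilon^2$, and (5.1) applies. For the other $N$, we estimate the product with $\overline{\psi_K^z}$ in $L^1$ by (3.5). This gives
$$\sum_{M\ge K/8}\ \sum_N\varepsilon c_M\Big(\frac{\min(N,K)}{\max(N,K)}\Big)^{1/2}c_Nc_K\lesssim\varepsilon^2c_K^2,$$
since either $N\lesssim K\sim M$ or $N\sim M\gg K$.

*The terms with $\beta_M$.* For $N\le32M$, (3.5) gives $\|\Xi_M\psi_N^z\|_{L^2}\lesssim(N/M)^{1/2}c_Mc_N$. Hence
$$\begin{aligned}\big\|\beta_M\psi_{\le32M}\overline{\psi_K^z}\big\|_{L^1}&\lesssim\|\Xi_M\psi_K^z\|_{L^2}\Big(\|\Xi_M\psi_{\le32M}\|_{L^2}+\varepsilon\|\Gamma\|_{L^2L^\infty}\|\psi\|_{L^\infty L^2}\Big)\\&\lesssim\varepsilon^2(K/M)^{1/2}c_Mc_K .\end{aligned}$$
The sum over $M\ge K/8$ is $O(\varepsilon^2c_K^2)$. ∎

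## 7. Proof of Proposition 3

### 7.1. Mass and momentum

Let $u$ be a component of $\psi_K$. Let $\kappa$, $\mathcal W$, $B$, $\mathcal N$ be its coefficients and source term. Put
$$n=|u|^2,\qquad p=\operatorname{Im}(\bar u\nabla u),\qquad j=2\kappa p .$$
Direct differentiation gives
$$\partial_tn+\partial_l(j_l+\mathcal W^ln)=E_0,$$
$$\partial_tj_k+\partial_l\big(\mathcal W^lj_k+4\kappa^2\operatorname{Re}(\partial_ku\,\partial_l\bar u)\big)-\partial_k\partial_l(\kappa^2\partial_ln)=E_k .$$
Here $E_0=2\operatorname{Re}(\bar u\mathcal N)$ and
$$\begin{aligned}E_k={}&2\kappa\Big(\operatorname{Im}(\bar{\mathcal N}\partial_ku+\bar u\,\partial_k\mathcal N)-\partial_k\kappa\,|\nabla u|^2-\partial_k\mathcal W^lp_l-n\,\partial_kB\Big)\\&+2(\partial_t\kappa+\mathcal W\cdot\nabla\kappa)p_k+4\kappa\,\partial_l\kappa\operatorname{Re}(\partial_ku\,\partial_l\bar u)-[\partial_k\partial_l,\kappa](\kappa\partial_ln).\end{aligned}$$

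A derivative of $u$, $\mathcal N$ or $\nabla\kappa$ is $K$ times a $K$-average of translates of that function. The functions $\kappa$ and $K^{-1}\nabla\kappa$ are bounded in $\mathcal M$. Also $\mathcal W\cdot\nabla\kappa$ is $O(\varepsilon^4)$ in $L^1L^\infty$. So (5.1) and Lemmas 5, 6 and 8 give
$$\|E_0\|_*+K^{-1}\|E_k\|_*\lesssim\varepsilon^2c_K^2. \tag{7.1}$$
Testing $E_0$ with $w=\mathbf 1_{[0,t]}$ gives, for small $\varepsilon$,
$$\|u\|_{L^\infty L^2}\le2c_K. \tag{7.2}$$
This improves (3.2).

### 7.2. The interaction identity

Let $v$ be a component of $\psi_N^z$, with $N\le K$. Mark its coefficients and densities by primes. Below, $u$ and unprimed quantities are evaluated at $x$, while $v$ and primed quantities are evaluated at $y$.

Let $d(x)=\sqrt{R^2+|x|^2}$, with derivatives $d_k$, $d_{kl}$ evaluated at $x-y$. The Hessian of $d$ is positive and at most $1/d$. On $|x|\le R$ it is at least $1/(CR)$. Also $|\nabla^3d|\le Cd^{-2}$.

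Define
$$\mathcal I(t)=\iint d_k\,(j_kn'-nj_k')\,dx\,dy .$$
By (7.2), $|\mathcal I|\le CKc_K^2c_N^2$. Integration by parts gives $\frac{d}{dt}\mathcal I=\mathcal J_1+\mathcal J_2+\mathcal J_3+\mathcal J_4$, where
$$\begin{aligned}\mathcal J_1&=\iint d_{kl}\Big(4\kappa^2\operatorname{Re}(\partial_ku\,\partial_l\bar u)\,n'+4\kappa'^2\,n\operatorname{Re}(\partial_kv\,\partial_l\bar v)-2j_kj_l'\Big),\\
\mathcal J_2&=\iint\partial_l\Delta d\,\big(\kappa^2n'\partial_ln-\kappa'^2n\,\partial_ln'\big)=\iint d_{kl}(\kappa^2+\kappa'^2)\,\partial_kn\,\partial_ln',\\
\mathcal J_3&=\iint d_{kl}(\mathcal W-\mathcal W')^l(j_kn'-nj_k'),\\
\mathcal J_4&=\iint d_k\,(E_kn'+j_kE_0'-E_0j_k'-nE_k').\end{aligned}$$

Put
$$Y=\kappa\bar v\nabla u+\kappa'u\nabla\bar v,\qquad\hat Y=\kappa v\nabla u-\kappa'u\nabla v,\qquad\|Y\|_d^2=\iint d_{kl}Y_k\bar Y_l .$$
Using $\bar u\nabla u=\frac12\nabla n+ip$, we find
$$\mathcal J_1=2\|Y\|_d^2+2\|\hat Y\|_d^2,\qquad\mathcal J_1+\mathcal J_2=4\|Y\|_d^2+\iint(\kappa-\kappa')^2d_{kl}\,\partial_kn\,\partial_ln'. \tag{7.3}$$

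We also have $jn'-nj'=2\operatorname{Im}(\bar uvY)$. Therefore
$$|\mathcal J_3|\le\|Y\|_d^2+\iint\frac{|\mathcal W-\mathcal W'|^2}{|x-y|}\,nn' .$$
By (4.3) and $\||x|^{-1}*n'\|_{L^\infty}\lesssim Nc_N^2$, the time integral of the last term is $O(\varepsilon^4Nc_K^2c_N^2)$.

The convolution of $d_k$ with a function in $L^\infty L^1$ lies in $\mathcal M$, uniformly in $R$. So (7.1), at the frequencies $K$ and $N$, gives $|\int_I\mathcal J_4\,dt|\lesssim\varepsilon^2Kc_K^2c_N^2$.

For small $\varepsilon$ we conclude, uniformly in $R$ and $z$, that
$$\int_I\big(\mathcal J_1+\mathcal J_2-\|Y\|_d^2\big)\,dt\le CKc_K^2c_N^2. \tag{7.4}$$

### 7.3. Separated frequencies

Let $K\ge C_0N$ and $R\ge1/N$. Put $\Theta=\Theta_N(u,v)$, which is finite because $I$ is compact. Frequency localization and translation invariance give
$$C^{-1}K^2\Theta\le\Theta_N(\nabla u,v)\le CK^2\Theta,\qquad\Theta_N(u,\nabla v)\le CN^2\Theta .$$

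Use the first expression for $\mathcal J_2$, and sum over the regions $|x-y|\le2^iR$ with weights $(2^iR)^{-2}$. By Cauchy–Schwarz,
$$\int_I|\mathcal J_2|\,dt\le CR^{-1}K\Theta\le CNK\Theta .$$
Since $\mathcal J_1\ge2\|Y\|_d^2$, (7.4) gives
$$\int_I\|Y\|_d^2\,dt\le CKc_K^2c_N^2+CNK\Theta .$$
Now $|\nabla u|^2|v|^2\le C|Y|^2+C|u|^2|\nabla v|^2$. Taking the supremum over $R$ and $z$, we obtain
$$K^2\Theta\le CKc_K^2c_N^2+CNK\Theta .$$
The constant $C$ here is absolute. Fix $C_0\ge2C$. The last term is then absorbed, and (3.3) holds with an absolute constant.

### 7.4. Comparable frequencies

Let $N\le K<C_0N$. Put $Y^0=\bar v\nabla u+u\nabla\bar v$, so that $Y=\kappa Y^0+(\kappa'-\kappa)u\nabla\bar v$. By (7.3) and (7.4),
$$\int_I\|Y^0\|_d^2\,dt\le CKc_K^2c_N^2+C\mathcal D,$$
where
$$\mathcal D=\int_I\iint\frac{|\kappa(x)-\kappa'(y)|^2}{|x-y|}\big(|\nabla u|^2+K^2|u|^2\big)\big(K^{-2}|\nabla v|^2+|v|^2\big).$$
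The two brackets are $\lesssim K^2c_K^2\,\Phi_K*\rho$ and $\lesssim c_N^2\,\Phi_K*\rho^z$, respectively. Also
$$|\kappa(x)-\kappa'(y)|\lesssim|\gamma(x)-\gamma(y)|+K^{-1}\langle Kz\rangle\|\nabla\gamma(t)\|_\infty .$$
By (5.4), (4.3) and $\||x|^{-1}*\rho\|_{L^\infty}\lesssim K$, we get $\mathcal D\lesssim\varepsilon^2K\langle Kz\rangle^2c_K^2c_N^2$.

Let $R\to0$. For small $\varepsilon$, Fatou's lemma gives
$$\int_I\mathcal J_0\,dt\le CK\langle Kz\rangle^2c_K^2c_N^2,\qquad\mathcal J_0=\iint\frac{|(x-y)^\perp\cdot Y^0|^2}{|x-y|^3}\,dx\,dy .$$

For $\eta\in S^1$ and $\tau\in\mathbb R$, let $\ell$ be the line $\{x\cdot\eta=\tau\}$. Polar coordinates in $x-y$ give
$$\mathcal J_0=\frac12\int_{S^1}\int_{\mathbb R}\iint_{\ell\times\ell}\big|\partial_\eta u(x)\,\bar v(y)+u(x)\,\partial_\eta\bar v(y)\big|^2\,d\tau\,d\eta .$$
The inner double integral is the squared Hilbert–Schmidt norm of an operator of rank at most two on $L^2(\ell)$. It is therefore at least half the squared modulus of the trace. This trace is $\partial_\tau\int_\ell u\bar v$. By the Fourier slice theorem,
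$$\|u\bar v\|^2_{\dot H^{1/2}}\le C\mathcal J_0 .$$
Hence (3.4) holds with an absolute constant.

Choose $C_*$ larger than the absolute constants obtained in (7.2), §7.3 and §7.4. Then choose $\varepsilon$ small. This proves Proposition 3. ∎

## 8. Proofs of the main results

### Proof of Theorem 1

We first check that $\Lambda(t_0)$ is finite and continuous on the interval of existence. In this paragraph, constants may depend on the solution and on a compact time interval. By (2.3),
$$\partial_t\psi_k=\partial_k\psi_0+ia_k\psi_0-ia_0\psi_k. \tag{8.1}$$
The functions $\psi_\alpha$ are bounded in $L^2_x$, and by (2.6) the $a_\alpha$ are bounded in $L_x^4$. So $\|\partial_t\psi_K\|_2\lesssim K^{1/2}$ for $K\le1$. For $K\ge1$, the norms of $\psi_K$ and $\partial_t\psi_K$ decay faster than any power of $K$. Since $c_K\gtrsim\min(K^\delta,K^{-s})$, the functions $\langle K\rangle\psi_K/c_K$ are uniformly bounded and uniformly Lipschitz in $t$ with values in $L_x^2$. After division by their right sides with $\Lambda=1$, (3.3) and the square of (3.4) involve time integrals whose integrands are at most
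$$CK^2\,\frac{\|\psi_K\|_2^2}{c_K^2}\,\frac{\|\psi_N\|_2^2}{c_N^2}.$$
This is bounded uniformly in $K$ and $N$. Thus $\Lambda$ is continuous, and $\Lambda(0)\le1$.

Take $s=2$. By Proposition 3 and continuity, $\Lambda\le C_*$ throughout the maximal forward interval of existence. By (3.2) and (3.8),
$$\|A(t)\|_2\le C\|A(0)\|_2,\qquad\|A(t)\|_\infty\le C\sum_KKc_K<\infty .$$
So (F1) shows that the solution exists for all $t\ge0$ and is unique. Reversing the orientation of the surface reverses $J$, which gives the result for $t\le0$. Each $F(t)$ is a proper embedding, by (F2).

By (3.7) and Bernstein's inequality,
$$\sum_K\|\psi_K\|_{L^4L^\infty}\lesssim\sum_KK^{1/2}c_K<\infty .$$
This gives $A\in L^4L^\infty$.

Next, $\psi$ is bounded in $H^1\cap L^\infty$ uniformly in time. By (2.4)–(2.6) and (8.1), $\partial_t\psi$ is uniformly bounded in $H^{-1}$. For each $K$, the function $t\mapsto\|\psi_K(t)\|_\infty$ is therefore Lipschitz and in $L^4$, so it tends to zero. It is dominated by $CKc_K$, which is summable. Hence $\|A(t)\|_\infty\to0$.

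For the last assertion take $s=k+3$. Then $\psi$ is uniformly bounded in $H^{k+2}$. By (2.6), $a$ is uniformly bounded in $W^{k,\infty}$. These bounds control $\|\nabla^kA\|_2$. ∎

### Proof of Corollary 2

Let $F_0^n$ be the mollification of $F_0$ at scale $1/n$. By Poincaré's inequality, $dF_0^n(x)$ is within $C\|\nabla^2F_0\|_2$ of $dF_0$ on average over $B(x,1/n)$. So the $F_0^n$ are admissible immersions with small $\int|A|^2$, and their metrics are equivalent to the Euclidean one uniformly in $n$.

Let $F^n$ be the corresponding global solutions, in the conformal coordinates of §2.2. Then $F^n(0)=F_0^n\circ\Psi_n$, where we normalize $\Psi_n(0)=0$. By (3.8), the maps $\Psi_n$ are uniformly bi-Lipschitz.

By (3.8) and (2.5), the bounds stated in the corollary hold for $F^n$ uniformly in $n$. By the Aubin–Lions lemma, a subsequence converges locally uniformly in time in $W^{1,p}_{\rm loc}$, for every $p<\infty$. We may also assume that $\Psi_n$ converges locally uniformly.

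The equation $(\partial_tF^n)^\perp=\gamma J\Delta F^n$ is linear in $\partial_tF^n$ and $\Delta F^n$, and these converge weakly in $L^{3/2}_{\rm loc}$. Its coefficients are bounded smooth functions of $\nabla F^n$, so they converge strongly in $L^3_{\rm loc}$. The equation therefore passes to the limit. ∎
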